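\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{exmp}[theo]{Example}
\newtheorem{ass}[theo]{Assumption}
\newtheorem{notn}[theo]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Xb}{\overline X}
\newcommand{\kk}{\overline k}
\newcommand{\QZ}{\mathbb Q_p/\mathbb Z_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\TT}{\mathbf T}
\newcommand{\fT}{\mathfrak T}
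\newcommand{\tors}{\mathrm{tors}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dlog}{dlog}

\title[Torsion zero-cycles on singular $K3$ surfaces]{Finiteness and uniform bounds for torsion zero-cycles on singular $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a $K3$ surface of geometric Picard rank $20$ over $\Q$, or more generally over a Galois number field $F$ of odd degree. We prove that the torsion subgroup of $\CH_0(X)$ is finite, and that its exponent is bounded in terms of $[F:\Q]$ alone. We obtain the same result over many totally real fields of even degree. Finiteness is predicted by the conjecture of Bass, and to our knowledge it had not been proved in full for any surface of positive geometric genus over a number field. For a diagonal quartic surface over $\Q$ we show that the order of the torsion subgroup has no prime factor larger than $5$.

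For the same surfaces we prove, at every prime $p$, the conjecture of Bloch and Kato on the image of the $p$-adic regulator on $\CH^2(X,1)$. The necessary higher cycles come from Hecke correspondences on compact Shimura curves.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a smooth projective surface over a number field $F$, and let $\CH_0(Y)=\CH^2(Y)$ be its Chow group of zero-cycles. Over the algebraic closure, Roitman's theorem identifies the torsion of this group with that of the Albanese variety. Over $F$ there are further torsion classes, namely those that vanish after a finite extension, and these are poorly understood. The finite generation conjecture of Bass, in its form for Chow groups, predicts the following.

\begin{conj}\label{conj} (see \cite{CT93} for a survey) For every smooth projective surface $Y$ over a number field, the group $\CH_0(Y)_{\tors}$ is finite.
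\end{conj}

Building on a method of Bloch, Colliot-Th\'el\`ene and Raskind (\cite{CTR91}) and Salberger (\cite{Sal93}) proved the conjecture when $H^2(Y,\cO_Y)=0$. The case of positive geometric genus is of a different nature. For instance, the analogous statement over $p$-adic fields is then false (\cite{AS07}).

The known results in this case concern the $p$-primary torsion for primes $p\geq5$. Langer and Saito (\cite{LS96}) treated self-products of semistable elliptic curves over $\Q$, using cycles constructed by Mildenhall (\cite{Mil92}) and Flach (\cite{Fla92}), and Langer and Raskind (\cite{LR99}) treated self-products of CM elliptic curves. Among $K3$ surfaces, Langer (\cite{Lan98}) treated the elliptic modular surface of level $4$ over $\Q$, and Otsubo (\cite{Ots00}) the Fermat quartic over $\Q$ and $\Q(i)$. These two $K3$ surfaces are \textit{singular}, that is, they have geometric Picard rank $20$. In this article we prove Conjecture \ref{conj} in full for all singular $K3$ surfaces over $\Q$, and over a large class of totally real fields.

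\subsection{Finiteness results}
The transcendental lattice $T$ of a singular $K3$ surface $X$ has complex multiplication by an imaginary quadratic field $K$. If $X$ is defined over $\Q$, let $\Sigma(X)$ be the set of primes $q$ that do not split in $K$ and whose decomposition group fixes no nonzero vector of $T\otimes\Q_\ell$, where $\ell\neq q$. This is a finite set (see Example \ref{sigma}).

\begin{defn}\label{admissible}
Let $X$ be a singular $K3$ surface over a totally real number field $F$. We call the pair $(X,F)$ \textit{admissible} if one of the following holds.
\begin{enumerate}
\item[(a)] The extension $F/\Q$ is Galois of odd degree.
\item[(b)] The surface $X$ is the base change of a surface $X_1/\Q$ with $\Sigma(X_1)\neq\emptyset$, and the primes in $\Sigma(X_1)$ split completely in $F$.
\end{enumerate}
\end{defn}

Every Galois number field of odd degree is totally real. Case (a) includes $F=\Q$ and imposes no condition on $X$. Our main theorem is the following.

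\begin{theo}\label{mainintro} (cf.~Theorems \ref{finite}, \ref{uniform})
\begin{enumerate}
\item[(i)] For every admissible pair $(X,F)$ the group $\CH_0(X)_{\tors}$ is finite.
\item[(ii)] For every $d\geq1$ there is an integer $m(d)\geq1$ that annihilates $\CH_0(X)_{\tors}$ for all admissible pairs with $[F:\Q]\leq d$.
\end{enumerate}
\end{theo}

There is no assumption on the reduction of $X$, and the bound in (ii) does not depend on the places of bad reduction. In concrete families the primes that can occur may be listed.

\begin{cor}\label{quarticintro} (cf.~Corollary \ref{quartic}, Example \ref{sigma})
For every smooth diagonal quartic surface $D$ over $\Q$, the group $\CH_0(D)_{\tors}$ is finite of order $2^a3^b5^c$ for some $a,b,c\geq0$. For the Fermat quartic, Conjecture \ref{conj} holds over every totally real field in which $2$ splits completely.
\end{cor}

A zero-cycle that becomes rationally trivial over an extension field is torsion. Hence for admissible pairs the kernel of $\CH_0(X)\to\prod_v\CH_0(X_{F_v})$, which measures the failure of the local-to-global principle for rational equivalence, is also finite and killed by $m([F:\Q])$.

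\subsection{The image of the regulator}
Conjecture \ref{conj} is closely related to a conjecture of Bloch and Kato (\cite[Conjecture 5.3]{BK90}) on the $p$-adic regulator. Saito and Sato studied this relation in \cite{SS10}, where the previously known cases are listed. We prove the following case of it.

\begin{theo}\label{regintro} (cf.~Corollary \ref{regulator})
Let $(X,F)$ be admissible. For every prime $p$, the image of
\[\reg:\CH^2(X,1)\otimes\Q_p\to H^1(F,H^2(\Xb,\Q_p(2)))\]
is the subspace $H^1_g$ of classes that are unramified almost everywhere and de Rham above $p$.
\end{theo}

The general framework of the proofs is that of Bloch, as developed in \cite{LS96}. We need three further inputs.
\begin{enumerate}
\item[1.] In Section \ref{shimura} we construct elements of $\CH^2(X,1)$ with boundary at a single prescribed place, which may be a place of bad reduction. Mildenhall and Flach used a modular unit on a Hecke correspondence. Compact Shimura curves have no such units, and we use the quotient of the two pullbacks of a differential form instead. (Classes of Flach type of another shape, on products of Shimura curves over $\Q$, appear in \cite{Wan23}.)
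\item[2.] In Section \ref{local} we show that the cohomology classes attached to torsion zero-cycles satisfy the local conditions of Bloch and Kato, up to a multiple that is independent of $p$.
\item[3.] In Section \ref{global} we bound a dual Selmer group independently of $p$, by a variant of the Chebotarev argument of \cite{Fla92}.
\end{enumerate}
We transfer local information to $X$ from an abelian surface that dominates it, losing only a bounded exponent, and we deduce finiteness from boundedness at the end. Gazaki and Love (\cite{GL24}) argue in this way for the non-divisible part of the Chow group of a geometrically Kummer surface over a $p$-adic field.

\subsection{Notation}
Number fields are subfields of $\Qb\subset\C$. We write $G_k$ for the absolute Galois group of a field $k$, and $\overline Y$ for the base change of a variety $Y$ to the algebraic closure. Cohomology is \'etale or continuous Galois cohomology. For an abelian group $B$ we put $B_\Q=B\otimes\Q$, and $B\{p\}$ is its $p$-primary torsion. Places $w$ of $\Qb$ are non-archimedean, and $\ord_w$ takes the value $1$ on the residue characteristic. We write $D_w\subset G_\Q$ for the decomposition group.

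\section{Singular $K3$ surfaces and boundary maps}\label{background}

\subsection{Background}
Let $Y$ be a smooth projective surface over a field $k$ of characteristic $0$. The group $\CH^2(Y,1)$ consists of the sums $\sum(C_i,h_i)$, with $h_i$ a nonzero rational function on a curve $C_i\subset Y$ and $\sum\dv(h_i)=0$, modulo tame symbols. Put
\[N_n(Y)=\ker\big(H^3(Y,\Z/p^n(2))\to H^3(k(Y),\Z/p^n(2))\big),\qquad N(Y)=\varinjlim_n N_n(Y).\]
By work of Bloch and of Merkurjev and Suslin (\cite{MS82}, see \cite[\S3]{CT93}), the regulator embeds $\CH^2(Y,1)/p^n$ in $N_n(Y)$, and there is an exact sequence
\begin{equation}\label{bloch}
0\to\CH^2(Y,1)\otimes\QZ\to N(Y)\to\CH_0(Y)\{p\}\to0.
\end{equation}
A class $c\in H^3(Y,\QZ(2))$ that vanishes on $\overline Y$ gives, by the Hochschild--Serre spectral sequence, a class
\[\overline c\in H^1(k,H^2(\overline Y,\QZ(2))).\]
If $Y$ is a $K3$ surface, then $\overline c$ is always defined, and the kernel of $c\mapsto\overline c$ is a quotient of $H^3(k,\QZ(2))$. A dominant rational map of surfaces acts on all these groups through its graph, and pullback preserves $N(-)$.

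\subsection{Singular $K3$ surfaces}\label{singular}
From now on $X$ is a singular $K3$ surface over a totally real field $F$. Let $T\subset H^2(X(\C),\Z(1))$ be its transcendental lattice and put $V_\ell=T\otimes\Q_\ell$.

By the theorem of Shioda and Inose (\cite{SI77}) and the sandwich theorem (\cite{Shi06,Ma13}), the surface $\Xb$ is dominated by the Kummer surface of a product of two isogenous CM elliptic curves. Composing with an isogeny, we obtain an elliptic curve $E/\Qb$ with $\End(E)_\Q=K$ imaginary quadratic, and dominant rational maps
\[f:Z=\Kum(A)\dashrightarrow\Xb,\qquad g:A=E\times E\dashrightarrow\Xb,\qquad \deg g=2\deg f.\]
The map $g^\star$ identifies $T_\Q$ with the transcendental part of $H^2(A(\C),\Q(1))$, and $g_\star g^\star=\deg g$ on $T$. The middle K\"unneth summand of $H^2(A(\C),\Q(1))$ is $\End H_1(E(\C),\Q)$, and the transcendental part consists of the $K$-antilinear endomorphisms. We denote the projection to transcendental parts by $x\mapsto x^{\tr}$.

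In particular $K$ acts on $T_\Q$ by algebraic correspondences. Put $M=FK$, and let $\iota$ generate $\Gal(M/F)$. The action of $K$ on the $2$-form shows that $G_M$ acts $K$-linearly on $V_\ell$, and that the other elements of $G_F$ act antilinearly, hence by reflections. By the theory of complex multiplication (\cite[Chapter I]{Sch88}) there is an algebraic Hecke character $\varphi$ of $M$, with values in $K$, such that
\[V_\ell\otimes\Qb_\ell\simeq\Ind_M^F\varphi_\ell\quad\text{for all }\ell.\]
Since $V_\ell$ is orthogonal, $\varphi$ is trivial on the id\`eles of $F$.

For a finite place $v$ of $F$, let $t_v$ be the multiplicity of the trivial representation in the local component of $\Ind_M^F\varphi$ at $v$. If $v|p$ and $\ell\neq p$, then
\begin{equation}\label{tv}
t_v=\dim H^0(F_v,V_\ell)=\dim_{\Q_p}D_{\mathrm{cris}}(V_p|_{G_{F_v}})^{\mathrm{Frob}=1}.
\end{equation}
If $p$ splits in $K$, then $E$ has ordinary reduction and $t_v=0$. If $v$ does not split in $M$, then $t_v=1$ when $\varphi_v=1$, and $t_v=0$ otherwise.

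\begin{exmp}\label{sigma}
Let $F=\Q$. Then $\Sigma(X)$ is the set of non-split primes $q$ with $\varphi_q\neq1$. If $q$ is inert and $\varphi_q$ is unramified, then $\varphi_q=1$, because $\varphi_q$ is trivial on $\Q_q^\times$. Hence $\Sigma(X)$ is finite.

Suppose that $X$ has good reduction at all split primes, and evaluate $\varphi$ on the principal id\`ele $\sqrt{\operatorname{disc}K}$. The archimedean factor is $-1$ and the factors at split primes are $1$. It follows that $\Sigma(X)\neq\emptyset$. For the Fermat quartic we get $\Sigma(X)=\{2\}$.
\end{exmp}

\subsection{Boundary maps}
Let $w$ be a place of $\Qb$ above $p$, and let $A_w=E_w\times E_w$ be the reduction of $A$. Let $\cN_w$ be the orthogonal complement of $\NS(A)$ in $\NS(A_w)_\Q$. Given $\sum(C_i,h_i)$, we take the divisors of the $h_i$ on the closures of the $C_i$ in the abelian scheme, with multiplicities normalized by $\ord_w$, and project their sum to $\cN_w$. This defines
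\[\partial_w:\CH^2(A,1)\to\cN_w.\]
On $\cK=\CH^2(\Xb,1)_\Q$ we write $\partial_w$ for $\partial_wg^\star$. For $\ell\neq p$ the cycle class map embeds $\cN_w\otimes\Q_\ell$ in the transcendental cohomology of $A$, which we identify with $V_\ell$ by $g^\star$. Let $r_w(\xi)\in V_\ell$ be the image of $\partial_w\xi$.

The regulator is compatible with localization sequences (cf.~\cite{Fla92,LS96}). Hence, up to sign, the restriction of $\reg(\xi)^{\tr}$ to a small open subgroup of the inertia group at $w$ is $r_w(\xi)$ times the $\ell$-adic tame character. It follows that $r_w$ commutes with correspondences among $A$ and $\Xb$, and that
\begin{equation}\label{equivariance}
r_{\sigma w}(\sigma\xi)=\sigma r_w(\xi)\qquad(\xi\in\cK,\ \sigma\in G_F).
\end{equation}

\begin{defn}\label{B}
Let $\cK(p)$ be the space of $\xi\in\cK$ with $\partial_w\xi=0$ for all $w\nmid p$. We say that $X/F$ \textit{has enough boundaries} if for every prime $p$ the map
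\[(r_w):\cK(p)^{G_F}\otimes\Q_\ell\to\bigoplus_{v|p}H^0(F_v,V_\ell)\qquad(\ell\neq p)\]
is surjective. Here the target is viewed as the space of $G_F$-equivariant $V_\ell$-valued functions on the places $w|p$.
\end{defn}

Equivalently, $\cK(p)^{G_F}$ contains $\sum_{v|p}t_v$ elements whose boundaries $(\partial_w\xi)_w$ are linearly independent over $\Q$. Thus the choice of $\ell$ does not matter. By averaging, the property descends from a finite Galois extension of $F$ to $F$. Note also that $\cK^{G_F}=\CH^2(X,1)_\Q$.

\section{Higher cycles from Shimura curves}\label{shimura}

In this section we prove that admissible pairs have enough boundaries. For a character $\chi:G_F\to\{\pm1\}$ put $\varphi^\chi=\varphi\cdot(\chi\circ N_{M/F})$, so that $V_\ell\otimes\chi$ is induced from $\varphi^\chi$. The main step is the following.

\begin{prop}\label{key}
Let $v$ be a finite place of $F$ that does not split in $M$, with $\varphi^\chi_v=1$. Assume that $[F:\Q]$ is odd, or that there is a finite place $u$, not split in $M$, with $\varphi^\chi_u\neq1$. Then there exists $\eta\in\cK$ such that $\sigma\eta=\chi(\sigma)\eta$ for all $\sigma\in G_F$, and such that $\partial_w\eta\neq0$ if and only if $w|v$.
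\end{prop}

\subsection{The Shimura curve}
We start with a reduction.

\begin{lem}\label{reduction}
It suffices to prove Proposition \ref{key} when $F\neq\Q$ and $v$ is inert in $M$.
\end{lem}
\begin{proof}
If $v$ is inert, put $k=F_v$. If $M_v=F_v(\sqrt a)$ is ramified, put $k=F_v(\sqrt{ab})$, where $F_v(\sqrt b)$ is the unramified quadratic extension. In both cases $kM_v/k$ is unramified quadratic. By weak approximation there is a totally real cubic extension $F'/F$ with a place $v'|v$ of completion $k$, in which $u$ (if given) splits completely. The hypotheses of the proposition hold for $F'$ and $v'$.

Let $\eta'$ be a solution over $F'$, and put $\eta=\sum_{\sigma\in G_F/G_{F'}}\chi(\sigma)\sigma\eta'$. By \eqref{equivariance} it has no boundary outside $v$. Let $w|v'$. The vector $r_w(\eta')$ lies in the line $H^0(k,V_\ell\otimes\chi)$, which equals the line $H^0(F_v,V_\ell\otimes\chi)$. Only the cosets that meet $D_w$ contribute to $r_w(\eta)$. Hence $r_w(\eta)=[k:F_v]\,r_w(\eta')\neq0$.
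\end{proof}

We make these assumptions until the end of the proof of the proposition.

\begin{lem}\label{psi}
There is a Hecke character $\psi$ of $M$, unramified at $v$ and with the infinity type of $E$, such that $\psi/\psi^\iota=\varphi^\chi$.
\end{lem}
\begin{proof}
Let $\psi_0$ be the composite of $N_{M/K}$ with a Hecke character of $K$ having the infinity type of $E$. Choosing the embedding of $K$ suitably, we may assume that $\varphi^\chi\psi_0^\iota/\psi_0$ has finite order. This character is trivial on the id\`eles of $F$, so it induces a representation $G_F\to\mathrm O_2(\C)$. View $\mathrm O_2(\C)$ as the normalizer of a maximal torus of $\mathrm{PGL}_2(\C)$. By Tate's theorem (\cite[\S6]{Ser77}) the representation lifts to $\mathrm{GL}_2(\C)$. The lift is induced from a character $\nu$ of finite order with $\nu/\nu^\iota=\varphi^\chi\psi_0^\iota/\psi_0$. Put $\psi=\psi_0\nu$.

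As $\varphi^\chi_v=1$, the character $\psi_v$ factors through the norm to $F_v$. We make it unramified by multiplying $\psi$ by $\mu\circ N_{M/F}$ for a suitable Hecke character $\mu$ of finite order.
\end{proof}

Let $\Pi$ be the automorphic induction of $\psi$ to $\mathrm{GL}_2$ over $F$. It is cuspidal of parallel weight $2$. It is unramified at $v$, and its Hecke eigenvalue there is $0$ because $v$ is inert. If $u$ is given, then $\Pi_u$ is supercuspidal because $\psi_u\neq\psi_u^\iota$.

Let $B/F$ be the quaternion algebra that is split at exactly one real place, the given one, and whose set of ramified finite places is $\emptyset$ if $[F:\Q]$ is odd and $\{u\}$ otherwise. By the Jacquet--Langlands correspondence, $\Pi$ transfers to $B^\times$. Choose a sufficiently small level $U=\prod U_\lambda$, maximal at $v$, under which the transfer has invariant vectors. Let $C/F$ be the Shimura curve of level $U$. It is smooth and projective, but not necessarily geometrically connected. Let $J$ be the product of the Jacobians of the components of $\overline C$.

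Let $b_v=\operatorname{diag}(\varpi_v,1)\in B_v^\times$, with $\varpi_v$ a uniformizer, and let $C'$ be the curve of level $U\cap b_vUb_v^{-1}$. The natural projection and translation by $b_v$ give maps $\pi_1,\pi_2:C'\to C$. Both are \'etale of degree $n=Nv+1$ and bijective on geometric components. Put $\TT=\pi_{2\star}\pi_1^\star$ and $\TT'=\pi_{1\star}\pi_2^\star$.

Fix a prime $\ell$ that lies below neither $u$ nor $v$, and write $H_1$ for the Tate module tensored with $\Qb_\ell$. We use the following known facts.
\begin{enumerate}
\item[(S1)] (\cite{Car86a}) Let $\lambda$ be a finite place where $B$ splits, and let $U^0_\lambda\supset U_\lambda$ be a maximal compact subgroup. For small levels $U^\lambda$ away from $\lambda$, the curves of level $U^0_\lambda U^\lambda$ have smooth proper models at $\lambda$. The transition maps, and the translations by the adelic group away from $\lambda$, extend to finite \'etale maps of these models.
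\item[(S2)] (\cite{Car86a,Jar99}) At $v$ the curve $C'$ has a regular model, finite and flat over the model of $C$ through $\pi_1$ and $\pi_2$. Its special fiber is reduced, and is the union of two smooth curves $C^+$ and $C^-$. On $C^+$ the map $\pi_1$ is an isomorphism onto the special fiber of $C$, and $\pi_2$ is the Frobenius, up to an automorphism coming from the center. On $C^-$ the roles are reversed.
\item[(S3)] (\cite{Car86b}) The module $H_1(J)$ has a direct summand $P$, for the actions of $G_F$, $\TT$, $\TT'$ and the center, which is a twist of $\Ind_M^F\psi_\ell$ by a character. The center acts on $P$ by scalars, and $\TT,\TT'$ act by multiples of the Hecke eigenvalue of $\Pi_v$, hence by $0$.
\end{enumerate}
A Hodge--Tate character of $G_F$ is a power of the cyclotomic character up to finite order. Comparing weights, we see that $P$ and $H_1(E)$ are isomorphic on an open subgroup of $G_F$.

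\subsection{Construction of the cycles}
Put
\[\Lambda=\{\alpha\in\Hom(J,E):\alpha\TT=\alpha\TT'=0\}.\]
Let $\alpha,\beta\in\Lambda$, and choose morphisms $\overline C\to E$ inducing them, denoted by the same letters. The sum in $E$ of the divisor $\beta_\star\TT x$ is constant as $x$ runs through a component of $\overline C$. Since $\TT$ permutes the components and $E(\Qb)$ is divisible, we may translate $\beta$ on each component so that all these constants vanish. We do the same for $\alpha$ and $\TT'$. Thus we have linear equivalences
\begin{equation}\label{normalization}
\beta_\star\TT x\sim n[0],\qquad\alpha_\star\TT'x\sim n[0]\qquad\text{for all }x\in C(\Qb).
\end{equation}

Let $s$ be a rational $1$-form on $\overline C$, nonzero on each component, with divisor $z=\sum z_xx$. Put
\[h=\pi_1^\star s/\pi_2^\star s,\qquad\kappa=(\alpha\pi_1,\beta\pi_2):\overline{C'}\to A.\]
The maps $\pi_i$ are \'etale, so $\dv(h)=\pi_1^\star z-\pi_2^\star z$, and
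\[\kappa_\star\dv(h)=\sum_xz_x\big(\{\alpha(x)\}\times\beta_\star\TT x-\alpha_\star\TT'x\times\{\beta(x)\}\big).\]
We work modulo divisors of functions on fibers of the two projections $A\to E$. By \eqref{normalization} the above cycle is then equivalent to $n(\alpha_\star z\times\{0\}-\{0\}\times\beta_\star z)$. Moreover $\TT z\sim nz\sim\TT'z$, so both $n\alpha_\star z$ and $n\beta_\star z$ are linearly equivalent to $n\deg(z)[0]$. Hence the cycle is equivalent to $0$. We obtain an element
\[\xi_{\alpha,\beta}=\kappa_\star(\overline{C'},h)+(\text{terms supported on fibers})\in\CH^2(A,1).\]

For $w|v$, let $\Phi_w$ be the endomorphism of the reduction of $J$ defined by the correspondence $C^+$. Let $\alpha^\vee:E\to J$ be the dual of $\alpha$.

\begin{lem}\label{boundary}
There is a constant $\gamma\in\Q^\times$ with the following property. If $w$ lies above a place $\lambda$ of $F$ where $B$ splits, then
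\[\partial_w\xi_{\alpha,\beta}=\begin{cases}0&\text{if }\lambda\neq v,\\ \gamma\cdot(\beta\Phi_w\alpha^\vee)^{\tr}&\text{if }\lambda=v.\end{cases}\]
\end{lem}
\begin{proof}
Over a large number field, choose semistable models of $C$ and $C'$ at $w$ to which $\alpha,\beta,\pi_1,\pi_2$ extend. Each component $\Gamma$ of the special fiber of $C'$ defines a valuation $\ord_\Gamma$ extending $\ord_w$. Modulo the classes of the two fibers, we identify $\NS(A_w)$ with $\End(E_w)$. The class of $\kappa_\star\Gamma$ is then
\[e_\Gamma=(\beta\pi_2|_\Gamma)_\star(\alpha\pi_1|_\Gamma)^\star.\]
The terms of $\xi_{\alpha,\beta}$ supported on fibers contribute only classes of fibers. Therefore
\[\partial_w\xi_{\alpha,\beta}=\sum_\Gamma\ord_\Gamma(h)\,e_\Gamma^{\tr}.\]
Note that $e_\Gamma=0$ unless $\pi_1\Gamma$ and $\pi_2\Gamma$ are both curves of positive genus.

\textbf{Claim:} For every component $\Delta$ of the special fiber of $C$ we have
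\[\sum_{\pi_1\Gamma=\Delta}e_\Gamma=0=\sum_{\pi_2\Gamma=\Delta}e_\Gamma.\]

Indeed, lift a general point $x_0\in\Delta$ to a point $x\in C(\Qb)$. The divisor $\pi_1^\star x$ specializes to $\sum_{\pi_1\Gamma=\Delta}(\pi_1|_\Gamma)^\star x_0$. By \eqref{normalization} its image under $\beta\pi_2$ has sum zero in $E_w$. This gives the first equality. The same argument, applied to the duals of the $e_\Gamma$, gives the second.

We next compute $\ord_\Gamma(h)$. Let $x$ be a valuation of the function field of a component of $\overline C$ extending $\ord_w$. Extend it to a valuation $\tilde x$ on the tower of Shimura curves of all levels. It has a center on each of the models in (S1). Let $\omega(\tilde x)$ be the pullback to the tower of a generator of the relative differentials at this center. By (S1), and up to units for $\tilde x$, the form $\omega(\tilde x)$ is independent of the choices, and its formation commutes with $U_\lambda^0$ and with the adelic group away from $\lambda$. The extensions of $x$ are conjugate under $U$, which fixes $s$. Hence
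\[a(x)=\tilde x\big(s/\omega(\tilde x)\big)\]
depends only on $x$. We write $a(\pi_i\Gamma)$ for its value on the restriction of $\ord_\Gamma$ along $\pi_i$.

Suppose that $\lambda\neq v$. Then $b_v$ belongs to the adelic group away from $\lambda$. Since $h=s/b_v^\star s$, we get $\ord_\Gamma(h)=a(\pi_1\Gamma)-a(\pi_2\Gamma)$. The Claim gives $\partial_w\xi_{\alpha,\beta}=0$.

Suppose that $\lambda=v$. By (S2), only the components of $C^+$ and $C^-$ can have $e_\Gamma\neq0$. For these we have
\[\ord_\Gamma(h)=a(\pi_1\Gamma)-a(\pi_2\Gamma)+j(\Gamma),\qquad j(\Gamma)=\ord_\Gamma(\pi_1^\star\omega_1/\pi_2^\star\omega_2),\]
where $\omega_i$ generates the relative differentials of the smooth model of $C$ at the generic point of $\pi_i\Gamma$. Along $C^+$ the map $\pi_1$ is generically \'etale and $\pi_2$ is inseparable, so $j<0$. Along $C^-$ we have $j>0$.

By (S1), the function $j$ is unchanged by shrinking the level away from $v$ and by translations away from $v$. These translations act transitively on the geometric components, since $F$ contains totally positive elements of valuation $1$ at $v$. Hence $j$ takes constant values $j^+<0<j^-$ on $C^+$ and $C^-$. These values do not depend on $w|v$, because the models are defined over the valuation ring of $v$. Finally, the correspondence $C^-$ induces $\TT-\Phi_w$, and $\beta\TT=0$. The Claim now gives the formula with $\gamma=j^+-j^-$.
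\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $\eta_{\alpha,\beta}$ be the average of $\chi(\sigma)\sigma(g_\star\xi_{\alpha,\beta})$ over $\sigma\in G_F$. By Lemma \ref{boundary} and \eqref{equivariance}, it has no boundary above the places $\lambda\neq v$ where $B$ splits. If $w|u$, then $r_w(\eta_{\alpha,\beta})$ lies in $H^0(F_u,V_\ell\otimes\chi)=0$. It remains to choose $\alpha,\beta$ so that $r_w(\eta_{\alpha,\beta})\neq0$ for one, and hence for every, place $w|v$.

Consider the linear map
\[\rho_{\alpha,\beta}:\End H_1(J)\to V_\ell\otimes\Qb_\ell,\qquad\Theta\mapsto g_\star(\beta\Theta\alpha^\vee)^{\tr},\]
and let $\rho^\chi_{\alpha,\beta}$ be the average of $\chi(\sigma)\sigma\rho_{\alpha,\beta}\sigma^{-1}$. Since $\Phi_{\sigma w}=\sigma\Phi_w\sigma^{-1}$ on $H_1(J)$, Lemma \ref{boundary} gives
\[r_w(\eta_{\alpha,\beta})=\gamma\cdot\rho^\chi_{\alpha,\beta}(\Phi_w).\]
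The right side is bilinear in $(\alpha,\beta)$. It is therefore enough to make it nonzero for some $\alpha,\beta\in\Lambda\otimes\Qb_\ell$.

Call a linear map \textit{potentially equivariant} if it commutes with an open subgroup of $G_F$. By Faltings' theorem (\cite{Fal83}), $\beta$ can be any potentially equivariant map $H_1(J)\to H_1(E)$ with $\beta\TT=\beta\TT'=0$. As $\TT$ and $\TT'$ are adjoint, $\alpha^\vee$ can be any potentially equivariant map $H_1(E)\to H_1(J)$ with $\TT\alpha^\vee=\TT'\alpha^\vee=0$. By (S3) we may take for $\alpha^\vee$ an isomorphism $H_1(E)\simeq P$, and for $\beta$ the projection to $P$, followed by the inverse of this isomorphism and by any $b\in(K\otimes\Qb_\ell)^\times$.

Let $P=P_1\oplus P_2$ be the decomposition into eigenlines of $G_M$, and put
\[Q=\Hom(P_1,P_2)\oplus\Hom(P_2,P_1)\simeq\Ind_M^F(\psi/\psi^\iota)_\ell\simeq V_\ell\otimes\chi\otimes\Qb_\ell.\]
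Then $\rho_{\alpha,\beta}$ is the $G_F$-equivariant projection $\End H_1(J)\to Q$, followed by a potentially equivariant isomorphism $Q\simeq V_\ell\otimes\Qb_\ell$. As $b$ varies we obtain all such isomorphisms. Hence we can choose $b$ so that $\rho^\chi_{\alpha,\beta}=\rho_{\alpha,\beta}$.

By (S2) and (S3), $\Phi_w$ acts on $P$ as a nonzero multiple of a Frobenius element at $w$. Since $v$ is inert in $M$, it exchanges $P_1$ and $P_2$. Its projection to $Q$ is thus nonzero, and so $\rho_{\alpha,\beta}(\Phi_w)\neq0$.
\end{proof}

\subsection{Admissible pairs}

\begin{theo}\label{enough}
If $(X,F)$ is admissible, then $X/F$ has enough boundaries.
\end{theo}
\begin{proof}
We need only consider primes $p$ that do not split in $K$.

\textbf{Case (a):} The local degrees of $F$ are odd, so no place $v|p$ splits in $M$. Thus $t_v\leq1$. For each $v$ with $t_v=1$ we apply Proposition \ref{key} with $\chi=1$.

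\textbf{Case (b):} We may replace $F$ by its Galois closure over $\Q$. If $p\in\Sigma(X_1)$, then $t_v=0$ for all $v|p$. Otherwise $V_\ell$ restricts on $G_{\Q_p}$ to the sum of the trivial character and the quadratic character of $K\otimes\Q_p$.

Let $v|p$, let $F_0\subset F$ be its decomposition field, and let $v_0$ be the place of $F_0$ below $v$. The space $H^0(F_v,V_\ell)$ is a sum of one or two lines, on which $\Gal(F/F_0)=\Gal(F_v/\Q_p)$ acts by distinct characters $\chi$ with values in $\{\pm1\}$. For each of them we apply Proposition \ref{key} to $F_0$, $\chi$ and $v_0$, with $u$ any place above a prime of $\Sigma(X_1)$. This is allowed because $u$ has local degree $1$ and $\chi$ is trivial at $u$. The resulting element is fixed by $G_F$. Its boundary is supported above $v$, which is the only place of $F$ above $v_0$, and it spans the line of character $\chi$.
\end{proof}

\section{The local conditions}\label{local}

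For the remainder of the article we fix the following set-up.

\begin{ass}\label{setup}
The field $L\supset K$ is a finite Galois extension of $F$. The curve $E$ and the maps $f,g$ are defined over $L$, the curve $E$ has everywhere good reduction over $L$, and $G_L$ acts trivially on $\NS(\Xb)$.
\end{ass}

\begin{notn}
Let $\delta=|\operatorname{disc}T|$. Let $\pr$ and $\pr'$ be $\delta$ times the orthogonal projections of $H^2(X(\C),\Z(1))$ to $T_\Q$ and $\NS(\Xb)_\Q$. They take values in $T$ and $\NS(\Xb)$, and $\pr+\pr'=\delta$. For a prime $p$ put
\[V=V_p(1),\qquad W=T\otimes\QZ(1).\]
For $c\in H^3(X_k,\QZ(2))$ put $c_T=\pr(\overline c)\in H^1(k,W)$. If $k$ is a non-archimedean local field, $H^1_g(k,V)$ is the subspace defined in \cite[\S3]{BK90}; it is all of $H^1(k,V)$ when the residue characteristic is not $p$. Its image in $H^1(k,W)$ is denoted by $H^1_g(k,W)$.
\end{notn}

\begin{prop}\label{localprop}
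Let $k$ be the completion of $L$ at a finite place, with absolute ramification index $e$, and let $c\in N(X_k)$.
\begin{enumerate}
\item[(i)] If the residue characteristic is not $p$, then $\deg(g)\,c_T\in H^1_g(k,W)$.
\item[(ii)] If the residue characteristic is $p\geq5$ and $e<p-1$, then $\deg(f)\,c_T\in H^1_g(k,W)$.
\item[(iii)] If the residue characteristic is $p$, then $p^bc_T\in H^1_g(k,W)$ for an integer $b$ that depends only on $k$ and on $g:A_k\dashrightarrow X_k$.
\end{enumerate}
\end{prop}

\subsection{Places not above $p$}

\begin{lem}\label{awayp}
Let $Y$ be a $K3$ or abelian surface with good reduction over a local field $k$ of residue characteristic different from $p$. If $c\in N(Y)$ vanishes on $\overline Y$, then $\overline c$ comes from $H^1(k,H^2(\overline Y,\Q_p(2)))$.
\end{lem}
\begin{proof}
Let $Y_0$ be the special fiber. By the Weil conjectures, the unramified $H^1$ of the divisible module $H^2(\overline Y,\QZ(2))$ vanishes. So the residue map is an isomorphism
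\[H^1(k,H^2(\overline Y,\QZ(2)))\simeq H^2(\overline{Y_0},\QZ(1))^{\mathrm{Frob}}.\]
The residue of $c$ in $H^2(Y_0,\QZ(1))$ vanishes at the generic point, so it comes from the divisible group $\Pic(Y_0)\otimes\QZ$. Thus $\overline c$ lies in the maximal divisible subgroup, which is the image of $H^1(k,H^2(\overline Y,\Q_p(2)))$.
\end{proof}

To prove Proposition \ref{localprop} (i), apply the lemma to $g^\star c$ and use $\pr\circ\, g_\star g^\star=\deg(g)\pr$.

\subsection{Places above $p$ of small ramification}

\begin{proof}[Proof of Proposition \ref{localprop} (ii)]
Since $p$ is odd, the Kummer surface $Z_k$ has a smooth projective model $\mathcal Z$ whose special fiber $Y$ is a $K3$ surface. Let $j:Z_k\to\mathcal Z$ be the inclusion. Put $\tau_n=\tau_{\leq2}Rj_\star\mu_{p^n}^{\otimes2}$, and let $\mathcal M_n^q$ be the restriction of $R^qj_\star\mu_{p^n}^{\otimes2}$ to $Y$. We use the $p$-adic \'etale Tate twists $\fT_n=\fT_n(2)$ of Schneider and Sato (\cite{Sat07}). They have Bockstein triangles and products, and they fit in distinguished triangles
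\[\fT_n\to\tau_n\to W_n\Omega^1_{Y,\log}[-2]\to\fT_n[1].\]

\textbf{Step 1:} The map $H^4(\mathcal Z,\fT_n)\to H^4(\overline Z,\Z/p^n(2))=\Z/p^n$ is bijective.

It is surjective, because the square of the exceptional divisor has degree $-32$. By the Bockstein triangles it suffices to show that $H^4(\mathcal Z,\fT_1)$ has order at most $p$. By proper base change we may compute on $Y$, where the cohomology sheaves of $\fT_1$ are $\mathcal M_1^0$, $\mathcal M_1^1$ and $\mathcal F=\ker(\mathcal M_1^2\to\Omega^1_{Y,\log})$. We use the filtration of Bloch and Kato (\cite[Corollary 1.4.1]{BK86}).
\begin{itemize}
\item We have $H^4(Y,\mathcal M_1^0)=0$, since $Y$ has $p$-cohomological dimension at most $3$.
\item Over $k(\mu_p)$, the analog of $\mathcal M_1^1$ has top graded piece $(\Omega^1_{\log}\oplus\Z/p)\otimes\mu_p$, and its other graded pieces are coherent sheaves, up to Frobenius. The group $\Gal(k(\mu_p)/k)$ has order prime to $p$. Since $e<p-1$, its inertia subgroup has no invariants on the top piece. Hence $H^3(Y,\mathcal M_1^1)=0$.
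\item Since $ep/(p-1)<p$, the graded pieces of $\mathcal F$ are $\Omega^2_{Y,\log}$ and copies of $\Omega^1_Y$. We have $H^2(Y,\Omega_Y^1)=0$ for a $K3$ surface (\cite{RS76}), and $H^2(Y,\Omega^2_{Y,\log})$ is dual to $H^1(Y,\Z/p)=\Z/p$ (\cite{Mil86}).
\end{itemize}
This proves Step 1. It follows that the maps $H^4(\mathcal Z,\fT_1)\to H^4(\mathcal Z,\fT_{n+1})$ and $H^4(\mathcal Z,\fT_n)\to H^4(\mathcal Z,\tau_n)$ are injective. Therefore the maps
\[H^3(\mathcal Z,\fT_{n+1})\to H^3(\mathcal Z,\fT_n),\qquad H^3(\mathcal Z,\tau_n)\to H^1(Y,W_n\Omega^1_{Y,\log})\]
are surjective. Let $\widetilde N_n\subset H^3(\mathcal Z,\tau_n)$ be the preimage of $\Pic(Y)/p^n$ under the second map. The two surjections show that $\widetilde N_{n+1}\to\widetilde N_n$ is surjective.

\textbf{Step 2:} We have $N_n(Z_k)\subset\widetilde N_n$ (cf.~\cite{LS96,SS10}).

The group $H^3(\mathcal Z,\tau_n)$ is the kernel of $H^3(Z_k,\Z/p^n(2))\to H^0(Y,\mathcal M^3_n)$. A section of $\mathcal M_n^3$ that vanishes at the generic point of $Y$ is zero. For $n=1$ this is \cite[Proposition 6.1]{BK86}, after adjoining $\mu_p$. The general case follows by induction, since $\mathcal M_1^3\to\mathcal M_n^3$ is injective at the generic point by the Merkurjev--Suslin theorem. Thus $N_n(Z_k)\subset H^3(\mathcal Z,\tau_n)$.

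Over the henselization of $\mathcal Z$ at the generic point of $Y$, the group $H^3(-,\tau_n)$ again injects into the cohomology of the generic fiber. So a class in $N_n(Z_k)$ vanishes there. Its image in $H^1(Y,W_n\Omega^1_{Y,\log})$ then vanishes at the generic point, and hence lies in $\Pic(Y)/p^n$.

\textbf{Step 3:} The class $f^\star c$ comes from $N_n(Z_k)$ for some $n$. By Steps 1 and 2 it lifts to $\varprojlim H^3(\mathcal Z,\tau_n)$. For $p\geq5$, the image of this limit in $H^1(k,H^2(\overline Z,\Q_p(2)))$ is contained in $H^1_g$, by a theorem of Langer and Nekov\'a\v r (see \cite[Theorem 2.2.1]{SS10}). Thus $\overline{f^\star c}$ is the image of an element of $H^1_g$. We conclude by applying $\pr\circ f_\star$.
\end{proof}

\subsection{Arbitrary places above $p$}

\begin{proof}[Proof of Proposition \ref{localprop} (iii)]
Let $\mathcal R$ be the local ring of the N\'eron model of $A_k$ at the generic point of its special fiber. Then $\overline{\mathcal R}=\mathcal R\otimes_{\cO_k}\cO_{\kk}$ is a valuation ring of $\kk(A)$, and $\kk(A)^\times=\kk^\times\overline{\mathcal R}^\times$. Hence $\dlog$ maps $K_2(\kk(A))$ into $\overline{\mathcal R}\omega$, where $\omega$ is a N\'eron $2$-form. By the Merkurjev--Suslin theorem we obtain compatible $G_k$-equivariant maps
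\[\theta_n:H^2(\kk(A),\Z/p^n(2))\to\overline{\mathcal R}/p^n.\]

The group $H^2(A_{\kk},\Z/p^n(2))$ is generated by cup products of classes in $H^1(E_{\kk},\mu_{p^n})$ pulled back from the factors. Such a class is represented by a function whose divisor is divisible by $p^n$, and the logarithmic derivative of this function is a constant multiple of the N\'eron differential modulo $p^n$. In the limit these constants define the Hodge--Tate map of $E$, which is nonzero (\cite{Tat67,Col84}). So the $\theta_n$ induce a nonzero map $H^2(A_{\kk},\Z_p(2))\to\cO_{\C_p}$. It kills the N\'eron--Severi part, since that part vanishes at the generic point. Composing with $g^\star$ we get an equivariant map
\[\theta:H^2(\Xb,\Z_p(2))\to\cO_{\C_p}\]
that kills $\NS(\Xb)\otimes\Z_p(1)$ and is nonzero on $T\otimes\Z_p(1)$.

\textbf{Claim:} The class $\theta(c_T)\in H^1(k,\C_p/\cO_{\C_p})$ is zero.

Since $c\in N(X_k)$, the class $\overline c$ vanishes in $H^1(k,H^2(\kk(A),\QZ(2)))$. Hence $\theta(\overline c)$ vanishes in $H^1(k,\overline{\mathcal R}\otimes\QZ)$. The inclusion $k/\cO_k\to\mathcal R\otimes\QZ$ has an $\cO_k$-linear retraction, because its source is injective. Tensoring with $\cO_{\kk}$ gives an equivariant retraction of $\C_p/\cO_{\C_p}\to\overline{\mathcal R}\otimes\QZ$. Thus $\theta(\overline c)=0$, and $\theta(c_T)=\delta\,\theta(\overline c)=0$.

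We have $V\otimes\C_p\simeq\C_p\oplus\C_p(2)$, and $\theta$ is a projection to the first summand. By \cite{Tat67}, the modules $\C_p(i)$ with $i\neq0$ have no cohomology, and $H^1(k,\C_p)$ is a line over $k$. So $\theta$ identifies $H^1(k,V\otimes B^+_{\mathrm{dR}})$ with $H^1(k,\C_p)$. By \cite[Lemma 3.8.1]{BK90} it follows that
\[H^1_g(k,V)=\ker\big(\theta:H^1(k,V)\to H^1(k,\C_p)\big).\]
The image of $H^1(k,\cO_{\C_p})$ in $H^1(k,\C_p)$ is bounded. Indeed, the coboundaries form a continuous image of a Banach space of finite codimension in the Banach space of cocycles, so they are closed.

Choose $p^a$ killing the torsion of $H^2(k,T\otimes\Z_p(1))$. Then $p^ac_T$ is the image of some $y\in H^1(k,V)$, and by the Claim $\theta(y)$ lies in the above bounded set. The image of $H^1(k,T\otimes\Z_p(1))$ is a lattice in $\theta(H^1(k,V))$. Hence there is an $a'$, independent of $c$, such that $p^{a'}y$ is the sum of an integral class and a class in $H^1_g(k,V)$. We take $b=a+a'$.
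\end{proof}

Call a prime $p$ \textit{exceptional} if $p\leq3$, or if some place of $L$ above $p$ has absolute ramification index at least $p-1$. There are finitely many exceptional primes.

\begin{cor}\label{localcor}
\begin{enumerate}
\item[(i)] There is an integer $m_1\geq1$ such that for all primes $p$, all $c\in N(X)$ and all finite places $v$ of $F$, the localization of $m_1c_T$ lies in $H^1_g(F_v,W)$. It is the product of $[L:F]\deg(g)$ and of powers of exceptional primes.
\item[(ii)] For $\xi\in\CH^2(X,1)$ and $v|p$, the localization of $\reg(\xi)^{\tr}$ lies in $H^1_g(F_v,V)$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (i) follows from Proposition \ref{localprop} by restriction and corestriction. For (ii), apply (i) to the images of $\xi\otimes p^{-n}$ in $N(X)$ for all $n$.
\end{proof}

\section{The finiteness conjecture}\label{global}

In this section $X$ is a singular $K3$ surface with enough boundaries over a totally real field $F$. By Theorem \ref{enough}, the results apply to all admissible pairs.

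\subsection{Selmer groups}
Fix a prime $p$. By $S$ we always mean the set of places of $F$ above a finite set of primes, which includes $p$ and the primes below the places of bad reduction of $X$. Put $\mathcal L_v=H^1_g(F_v,V)$ for $v\in S$, and $\mathcal L_v=0$ at all other places. At finite places outside $S$ this is the unramified condition, for $V$ and for $W$ alike, by the Weil conjectures.

Let $\Sel_S(V)$ and $\Sel_S(W)$ be the Selmer groups defined by the $\mathcal L_v$ and by their images. The Tate dual of $V$ is $V_p$. Put $W^\ast=T^\vee\otimes\QZ$, and let $\Sel_S^\perp(V_p)$ and $\Sel_S^\perp(W^\ast)$ be defined by the orthogonal complements $\mathcal L_v^\perp$ and by their images.

Let $n_p$ be the smallest $p$-part of $\det(1-\rho\,|\,V_p)$, as $\rho$ runs through the elements of $G_M$ acting nontrivially. If $\rho$ is a Frobenius element at a place of $L$ where $E$ is ordinary, this determinant is a nonzero rational number, the same for all $p$ different from the residue characteristic. Hence $n_p=1$ for almost all $p$. Put $m_2=2\prod_pn_p^2$.

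\begin{lem}\label{chebotarev}
For all sufficiently large $S$ we have $m_2\Sel_S^\perp(W^\ast)=0$ and $\Sel_S^\perp(V_p)=0$.
\end{lem}
\begin{proof}
The groups $\Sel_S^\perp(W^\ast)$ are cofinitely generated and decrease as $S$ grows, so they stabilize. Let $x$ be a cocycle representing a class in the limit. This class is trivial at every finite place not above $p$.

Let $\sigma\in G_F\setminus G_M$. It acts by a reflection, so $\sigma^2$ acts trivially. If $\sigma$ lies in a decomposition group at a finite place not above $p$, it follows that $x(\sigma^2)=0$. By the Chebotarev density theorem and continuity,
\[(1+\sigma)x(\sigma)=x(\sigma^2)=0\qquad\text{for all }\sigma\in G_F\setminus G_M.\]
Let $F_\infty\supset M$ be the field cut out by $V_p$, and let $\tau\in G_{F_\infty}$. Comparing the above equality for $\sigma$ and $\tau\sigma$ gives $\sigma x(\tau)=-x(\tau)$. This holds for all $\sigma\notin G_M$, so $x(\tau)$ is fixed by $G_M$, and therefore it is killed by $n_p$. Thus $n_px$ is inflated from $\Gal(F_\infty/F)$.

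The subgroup $\Gal(F_\infty/M)$ is abelian of index $2$. Its cohomology with values in $W^\ast$ is killed by $\rho-1$ for each of its elements $\rho$, and hence by $n_p$. So $2n_p^2$ kills the class of $x$. The second assertion follows from the first.
\end{proof}

\begin{prop}\label{selmer}
For all sufficiently large $S$ the following are true.
\begin{enumerate}
\item[(i)] The cokernel of $\Sel_S(V)\to\Sel_S(W)$ is killed by $m_2$.
\item[(ii)] The space $\Sel_S(V)$ has dimension $\sum_{v\in S}t_v$.
\item[(iii)] The space $\Sel_S(V)$ is contained in the image of $\CH^2(X,1)\otimes\Q_p$.
\end{enumerate}
\end{prop}
\begin{proof}
By Flach's generalization of the Cassels--Tate pairing (\cite[Theorem 1]{Fla90}), the cokernel in (i) is dual to the cokernel of $\Sel_S^\perp(V_p)\to\Sel_S^\perp(W^\ast)$. So (i) follows from Lemma \ref{chebotarev}.

We next prove (ii). By weights, $H^0(F_v,V)=0$ for all finite $v$. If $v\nmid p$, local duality and \eqref{tv} give $\dim H^1(F_v,V)=t_v$. If $v|p$, then \cite[Proposition 3.8, Corollary 3.8.4]{BK90} and \eqref{tv} give $\dim H^1_g(F_v,V)=[F_v:\Q_p]+t_v$. At each real place $H^0(F_v,V)$ is a line, and $H^0(F,V_p)=0$. The Poitou--Tate formula for a Selmer group and its dual thus reads
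\[\dim\Sel_S(V)-\dim\Sel_S^\perp(V_p)=\sum_{v\in S}\dim\mathcal L_v-[F:\Q]=\sum_{v\in S}t_v.\]
We conclude by Lemma \ref{chebotarev}.

Lastly we prove (iii). Since $X$ has enough boundaries, there are $\sum_{v\in S}t_v$ elements $\xi_i\in\CH^2(X,1)$ whose boundaries are linearly independent and vanish outside $S$. The classes $\reg(\xi_i)^{\tr}$ are unramified outside $S$, so they lie in $\Sel_S(V)$ by Corollary \ref{localcor} (ii). Choose a correspondence $\epsilon$ on $X_L$, a combination of the diagonal and products of divisors, that acts on $H^2$ as a nonzero multiple of $\pr$. Taking the norm of $\epsilon\xi_i$ to $F$, we see that $\reg(\xi_i)^{\tr}$ lies in the image of $\CH^2(X,1)\otimes\Q_p$. By (ii) it remains to prove that these classes are linearly independent.

Suppose that $\sum a_i\reg(\xi_i)^{\tr}=0$ with $a_i\in\Z_p$. After multiplying the $a_i$ by a power of $p$, we have $\sum a_i\reg(\epsilon\xi_i)=0$ in $H^1(L,H^2(\Xb,\Z_p(2)))$. As $L$ is totally imaginary, $H^3(X_L,\Z/p^n(2))$ injects into $H^1(L,H^2(\Xb,\Z/p^n(2)))$. Hence $\sum a_i\epsilon\xi_i=0$ in $\CH^2(X_L,1)/p^n$ for every $n$.

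For each $w$, the map $\partial_w$ sends $\CH^2(X_L,1)$ into a finitely generated subgroup of $\cN_w$, and $\partial_w\epsilon$ is a nonzero multiple of $\partial_w$. It follows that $\sum a_i\partial_w\xi_i=0$ in $\cN_w\otimes\Q_p$ for all $w$, including those above $p$. Therefore all the $a_i$ vanish.
\end{proof}

\begin{cor}\label{regulator}
For every prime $p$, the image of $\CH^2(X,1)\otimes\Q_p$ under the regulator is $H^1_g(F,H^2(\Xb,\Q_p(2)))$.
\end{cor}
\begin{proof}
For the summand $V$ this follows from Corollary \ref{localcor} (ii) and Proposition \ref{selmer} (iii). For the summand $\NS(\Xb)\otimes\Q_p(1)$, Kummer theory identifies $H^1_g$ with $(\NS(\Xb)\otimes L^\times\otimes\Q_p)^{\Gal(L/F)}$. This space is spanned by the regulators of norms of products of a divisor and a constant.
\end{proof}

\subsection{Proof of Theorem \ref{mainintro}}

\begin{theo}\label{finite}
The group $\CH_0(X)_{\tors}$ is finite, and it is killed by
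\[m=96\,\delta\,[L:F]\,m_1m_2.\]
\end{theo}
\begin{proof}
Fix a prime $p$. Let $R\subset\overline N$ be the images of $\CH^2(X,1)\otimes\QZ$ and $N(X)$ in $H^1(F,H^2(\Xb,\QZ(2)))$. By \eqref{bloch} there is a surjection
\[\CH_0(X)\{p\}\to\overline N/R.\]
Its kernel is a subquotient of $H^3(F,\QZ(2))$, which is finite and killed by $2$.

\textbf{Step 1:} The group $\overline N/R$ is killed by $m/2$.

Let $c\in N(X)$, and write $\delta\overline c=c_T+\pr'(\overline c)$. The restriction of $\pr'(\overline c)$ to $L$ lies in
\[H^1(L,\NS(\Xb)\otimes\QZ(1))=\NS(\Xb)\otimes L^\times\otimes\QZ.\]
The quotient $\NS(\Xb)/\Pic(X_L)$ embeds in the kernel of $\Br(L)\to\Br(X_L)$, so it is killed by $\deg c_2(X)=24$. Taking norms, we get $24[L:F]\pr'(\overline c)\in R$.

The class $c_T$ is unramified outside a finite set, and its localizations at the real places are killed by $2$. By Corollary \ref{localcor} (i) we have $2m_1c_T\in\Sel_S(W)$ for large $S$. By Proposition \ref{selmer} (i) and (iii) we get $2m_1m_2c_T\in R$. This proves Step 1.

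\textbf{Step 2:} The group $\overline N/R$ is cofinitely generated.

Fix $S_0$ such that Proposition \ref{selmer} holds for all $S\supset S_0$. Let $c\in N(X)$, and choose $S\supset S_0$ outside which $\overline c$ is unramified. The regulator classes that are unramified outside $S$ surject onto
\[\bigoplus_{v\in S\setminus S_0}H^1(F_v,H^2(\Xb,\Q_p(2))).\]
For the summand $V$ this follows by comparing the dimensions of $\Sel_S(V)$ and $\Sel_{S_0}(V)$. For the N\'eron--Severi summand it follows by using the $S$-units of $L$ and the finiteness of the class group. By Lemma \ref{awayp}, we can therefore change $\overline c$ by an element of $R$ so that it becomes unramified outside $S_0$. The classes unramified outside $S_0$ form a cofinitely generated group, which proves Step 2.

A cofinitely generated $\Z_p$-module of finite exponent is finite. Hence $\CH_0(X)\{p\}$ is finite and killed by $m$. Since $m$ does not depend on $p$, the theorem follows.
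\end{proof}

\begin{theo}\label{uniform}
The integer $m$ of Theorem \ref{finite} can be bounded in terms of $d=[F:\Q]$ alone.
\end{theo}
\begin{proof}
By a theorem of Shafarevich (\cite{Sha96}), the singular $K3$ surfaces over number fields of degree $d$ fall into finitely many isomorphism classes over $\Qb$. For each class fix a representative $X_0$, a curve $E$ and maps $f,g$. Fix also a number field $L_0\supset K$ over which they are defined and over which $E$ has everywhere good reduction.

Suppose that $\Xb\simeq\overline{X_0}$. Let $L$ be the Galois closure over $F$ of the extension of $FL_0$ that trivializes $H^2(\Xb,\mu_3)$ and $H^2(\overline{X_0},\mu_3)$. Its degree is bounded in terms of $d$. By Minkowski's lemma, $G_L$ acts trivially on both N\'eron--Severi groups.

We claim that an isomorphism $\phi:\Xb\to\overline{X_0}$ is defined over $L$. For $\sigma\in G_L$, the automorphism $\phi^{-1}\circ\sigma(\phi)$ acts trivially on $\NS(\Xb)$ and on $H^2(\Xb,\mu_3)$. Its action on the definite lattice $T$ has finite order and is trivial modulo $3$, so it is trivial. An automorphism of a complex $K3$ surface that acts trivially on $H^2$ is the identity, and the claim follows.

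Thus $L$ satisfies Assumption \ref{setup}, and $\delta$, $\deg(g)$ and $[L:F]$ are bounded. The exceptional primes are at most $\max(3,[L:\Q]+1)$. Above them the completions of $L$ range over finitely many extensions of completions of $L_0$, so the integers $b$ of Proposition \ref{localprop} (iii) are bounded. Hence $m_1$ is bounded.

Finally, fix two places of $L_0$ of different residue characteristics at which $E$ is ordinary. On $V_p$, the Frobenius elements of $L$ above them act as bounded powers of those of $L_0$. So the nonzero rational numbers $\det(1-\rho)$ attached to them range over a finite set, and $m_2$ is bounded.
\end{proof}

Theorems \ref{mainintro} and \ref{regintro} now follow from Theorems \ref{enough}, \ref{finite}, \ref{uniform} and Corollary \ref{regulator}.

\subsection{Diagonal quartic surfaces}

\begin{cor}\label{quartic}
Let $D\subset\mathbb P^3_\Q$ be given by $x_0^4+a_1x_1^4+a_2x_2^4+a_3x_3^4=0$, with $a_i\in\Q^\times$. Then $\CH_0(D)_{\tors}$ is finite, and $\CH_0(D)\{p\}=0$ for every $p\geq7$.
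\end{cor}
\begin{proof}
Here $K=\Q(i)$ and $\delta=64$. Let $E$ be the curve $y^2=x^3-4x$. By a theorem of Mizukami (see the appendix to \cite{ISZ11}), the Fermat quartic over $\Q(\mu_8)$ is the Kummer surface of a quotient of $E\times E$ by an isogeny of $2$-power degree. Its N\'eron--Severi group is generated by lines defined over $\Q(\mu_8)$. We may therefore take $\deg(g)$ to be a power of $2$, and
\[L=\Q\big(\mu_8,\sqrt[4]{a_1},\sqrt[4]{a_2},\sqrt[4]{a_3},E[3]\big).\]
Indeed, $E$ has good reduction outside $2$, and it acquires good reduction above $2$ once $E[3]$ is rational. The field $L$ is Galois of $2$-power degree, and its ramification indices above primes $p\geq5$ divide $4$. So no prime $p\geq7$ is exceptional.

Let $\rho\in G_K$ be a lift of Frobenius at a place above $5$. For $p\neq5$ its eigenvalues on $V_p$ are $\zeta(3+4i)/5$ and its inverse, where $\zeta$ is a root of unity in $K$. Hence
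\[\det(1-\rho\,|\,V_p)\in\{2/5,\ 4/5,\ 16/5,\ 18/5\},\]
and $n_p=1$ for $p\geq7$. Thus no prime $p\geq7$ divides the integer $m$ of Theorem \ref{finite}.
\end{proof}

\begin{rem}
We do not prove Conjecture \ref{conj} for singular $K3$ surfaces over all totally real fields. Admissibility is used only in Theorem \ref{enough}, and it excludes two situations that Proposition \ref{key} does not reach. The first is a place $v$ that splits in $M$ and has $t_v=2$, when $X$ does not descend to a suitable subfield. The second is a field of even degree over which $\Pi$ is a principal series at every finite place, so that it occurs on no Shimura curve.
\end{rem}

\end{document}
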